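\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\renewcommand{\O}[1]{\mathcal{O}\left(#1\right)}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\poly}{poly}

\title{Relative-Error Quantiles in Optimal Space via Efficient Encodings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study relative-error quantile estimation on data streams: $n$ items from an ordered universe of size $U$ arrive one at a time, and the rank of every element must be estimated within a factor of $1\pm\eps$. Offline, $\O{\eps^{-1}\log(\eps n)}$ words suffice. Previous deterministic streaming algorithms used a factor of $\min\{\log U,\log^2(\eps n)\}$ more, and the best randomized algorithm lost factors polynomial in $\log\frac1\eps$ and $\log\log n$. We remove these overheads with a deterministic one-pass algorithm that uses $\O{\eps^{-1}\log(\eps n)}$ words.

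We also determine the complexity in bits. For $\eps\le\frac1{100}$, $\eps n\ge4$ and $U\ge(\eps^{-1}\log n)^2$, the optimal space is $\Theta(\eps^{-1}\log(\eps n)\log(nU))$ bits for deterministic algorithms and $\Theta(\eps^{-1}\log(\eps n)\log U)$ bits for randomized algorithms. Our sketch has $\Theta(\log U)$ times as many entries as the offline summary, but encodes almost all of them in a constant number of bits each, relative to a small set of exactly stored reference points.
\end{abstract}

\section{Introduction}
Many datasets are too large to keep, yet their distributions must be monitored as they grow. Network latencies are a typical example: measurements arrive continuously, and an operator wants the median and the extreme percentiles without storing the measurements. A \emph{quantile sketch} answers such queries after one pass over the data. The basic question about these sketches is whether building them in one pass takes more memory than storing the final answer.

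\paragraph{Additive error.}
For a stream $x_1,\ldots,x_n$ over a universe of size $U$, let $\rank(x)$ be the number of items that are at most $x$. Estimating every rank to within $\eps n$ is well understood. Greenwald and Khanna~\cite{GK01} store $\O{\eps^{-1}\log(\eps n)}$ items, which is optimal for deterministic comparison-based algorithms~\cite{CV20}, and randomization removes the logarithm~\cite{KLL16}. The q-digest~\cite{SBAS04} works with the binary representations of the items and uses $\O{\eps^{-1}\log U}$ words. Gupta, Singhal and Wu~\cite{GSW24} reduced this to $\O{\eps^{-1}}$ words, matching the offline bound deterministically.

\paragraph{Relative error.}
An error of $\eps n$ says nothing about the tail of a distribution. The \emph{relative-error}, or \emph{biased}, quantile problem asks instead for error at most $\eps\cdot\rank(x)$. Reversing the order gives the same guarantee for the upper tail. Offline, it suffices to store the items whose ranks are roughly the powers of $1+\eps$, which takes $\O{\eps^{-1}\log(\eps n)}$ words.

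The streaming problem goes back to Gupta and Zane~\cite{GZ03}. To our knowledge, the best deterministic bounds are still $\O{\eps^{-1}\log(\eps n)\log U}$ words, due to Cormode, Korn, Muthukrishnan and Srivastava~\cite{CKMS06}, and $\O{\eps^{-1}\log^3(\eps n)}$ words, due to Zhang and Wang~\cite{ZW07}. Deterministic comparison-based algorithms must store $\Omega(\eps^{-1}\log^2(\eps n))$ items~\cite{CV20}. With randomization, Cormode, Karnin, Liberty, Thaler and Vesel\'y~\cite{CKLTV21} achieved $\O{\eps^{-1}\log^{3/2}(\eps n)}$ items. Gribelyuk, Sawettamalya, Wu and Yu~\cite{GSWY25} then came within a $\poly(\log\frac1\eps,\log\log n)$ factor of the offline bound. This line of work leaves the following question open:
\begin{center}
Can relative-error quantiles be maintained on a stream in the offline space bound,\\ and can this be done deterministically?
\end{center}

\subsection{Our Contributions}
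We answer both parts affirmatively. Throughout, a word has $\Theta(\log(nU))$ bits, and we assume $U\ge\max\{1/\eps,\log n\}$, which can be arranged by padding the universe. In the introduction we also assume $\eps n\ge4$.

\paragraph{Deterministic sketches.}
Our main result is the following.

\begin{theorem}[Informal version of Theorem~\ref{thm:det}]\label{thm:main}
There is a deterministic one-pass algorithm that uses $\O{\eps^{-1}\log(\eps n)}$ words and, at every time, estimates the rank of every element within a factor of $1\pm\eps$.
\end{theorem}

The algorithm need not know $n$. It improves the previous deterministic bounds by a factor of $\min\{\log U,\log^2(\eps n)\}$, and it also improves the randomized bounds; see Figure~\ref{fig:summary}. As consequences, inversions and out-of-order sliding-window counts can be approximated deterministically in the same space (Corollary~\ref{cor:apps}).

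\begin{figure}[!htb]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
Streaming algorithm & Type & Words of memory\\\hline\hline
\cite{CKMS06} & deterministic, bounded universe & $\O{\eps^{-1}\log(\eps n)\log U}$\\\hline
\cite{ZW07} & deterministic, comparison-based & $\O{\eps^{-1}\log^3(\eps n)}$\\\hline
\cite{CKLTV21} & randomized, comparison-based & $\O{\eps^{-1}\log^{3/2}(\eps n)}$\\\hline
\cite{GSWY25} & randomized, comparison-based & $\eps^{-1}\log(\eps n)\cdot\poly(\log\frac1\eps,\log\log n)$\\\hline\hline
Theorem~\ref{thm:main} (this work) & deterministic, bounded universe & $\O{\eps^{-1}\log(\eps n)}$\\\hline
\end{tabular}
\caption{Relative-error quantile sketches. The randomized bounds are for a single query and constant failure probability.}
\label{fig:summary}
\end{figure}

\paragraph{Randomized sketches.}
When the stream is much longer than the universe is large, the counters dominate the space. Randomization shortens them.

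\begin{theorem}[Informal version of Theorem~\ref{thm:rand}]
There is a randomized one-pass algorithm that uses $\O{\eps^{-1}\log(\eps n)\log U}$ bits and, with probability at least $1-1/U$, is correct for all queries at all times.
\end{theorem}

\paragraph{Lower bounds.}
Both algorithms are optimal up to constant factors.

\begin{theorem}[Informal version of Theorem~\ref{thm:lb}]
Let $\eps\le\frac1{100}$ and $U\ge(\eps^{-1}\log n)^2$. Randomized algorithms need $\Omega(\eps^{-1}\log(\eps n)\log U)$ bits, and deterministic algorithms need $\Omega(\eps^{-1}\log(\eps n)\log(nU))$ bits.
\end{theorem}

The randomized lower bound is a known counting argument (see~\cite{CKLTV21}), which we include for completeness. The additional $\eps^{-1}\log^2(\eps n)$ term for deterministic algorithms adapts the potential method of Wang~\cite{Wang25}.

Our algorithms are not comparison-based, so the gap between \cite{CV20} and \cite{ZW07} in that model remains. We make no claim about mergeability. The update time is polynomial in $1/\eps$ and $\log(nU)$, and we have not tried to optimize it.

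\subsection{Technical Overview}

\subsubsection{Efficient Encoding of an Oversized Summary}
Our approach resembles the efficient encoding idea of Wang, Woodruff, Xie and Zhou~\cite{WWXZ26}, developed for clustering and subspace embeddings. They allow a streaming summary to have more entries than the offline optimum, but store only a small global reference at full precision. The other entries are stored coarsely relative to that reference and are decoded when needed, so the overhead disappears into the word size.

Our summary has an overhead of $L=\Theta(\log U)$, so a coarse entry may take only $\O1$ bits. We divide the universe into $\O{\log(\eps n)}$ \emph{zones}, one for each scale of ranks. A zone is summarized by $\O{L/\eps}$ \emph{tokens} of equal mass. Its reference consists of $\O{1/\eps}$ exact points, which we insert into one global binary trie. Each new token adds $\O1$ trie nodes and is located at a leaf. Writing such a trie with $\O1$ bits per node is also the first step of~\cite{GSW24}. When ranks grow, part of a zone moves to the next scale and is re-encoded against new reference points.

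\subsubsection{Placing the Exact Counters}
The difficulty is that an item is usually far lighter than a token. It must wait in an exact counter until enough nearby items have arrived. One counter per leaf would give the bound of~\cite{CKMS06}. We can afford only $\O{\eps^{-1}\log(\eps n)}$ counters, so each covers an interval of many leaves, called a \emph{bucket}. Turning the contents of a bucket into a token causes an error of about one token for every query inside the bucket. A query can tolerate $\O L$ such errors per zone.

For additive error, \cite{GSW24} empties counters in batches and charges the error to the length of the batch. That charge is unavailable here. Many batches may land just to the right of a query while its rank barely changes. The need to shift space between scales in such situations was identified in~\cite{GSWY25}.

We choose the buckets by multiplicative weights, in the spirit of the reweighting technique for low crossing numbers~\cite{CW89}. Every query has a weight. It doubles when the query suffers an error, and it shrinks when a token is created to the left of the query. We keep the weight of each bucket below an $\O\eps$ fraction of the suitably discounted weight to its right, plus a small floor. The increase caused by a new token is then paid for by the decrease on its right, except for the floor. Hence the total weight stays below $\poly(U)$, and no query suffers more than $\O L$ errors in a zone. The same rule lets bucket weights grow geometrically from right to left, so $\O{\eps^{-1}\log(\eps n)}$ buckets suffice for all zones together.

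One obstacle remains. If the weight to the right of a bucket dropped, we would have to split the bucket without having a token to pay for the new trie nodes. We therefore work with upper bounds on the weights, called \emph{allowances}, and we retain unused allowance at the end of each zone. A bucket is then split only when it produces a token or when its zone is cut.

\subsection{Preliminaries}
Logarithms are in base $2$, and $[U]=\{0,\ldots,U-1\}$. For the upper bounds we assume that $\eps\in(0,1)$, that $U$ is a power of two, and that $U\ge1/\eps$ and $n\le2^U$. Space includes all working memory.

\begin{definition}[Relative-error rank sketch]
An \emph{$\eps$-sketch} of a stream over $[U]$ returns, for every $x\in[U]$, a number within $\eps\cdot\rank(x)$ of $\rank(x)$.
\end{definition}

Binary search over $x$ turns these answers into approximate quantiles.

A \emph{trie} is a binary tree with root $[U]$ in which every internal node is an interval whose two children are its halves. Its leaves, which we call \emph{cells}, partition $[U]$. A point belongs to at most $\log U$ internal nodes. The trie can be written in preorder with one bit per node.

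\begin{fact}[Kolmogorov's inequality]\label{fact:kol}
If $D_0=0,D_1,\ldots,D_T$ is a martingale, then $\Pr[\max_i|D_i|>z]\le\mathbb{E}[D_T^2]/z^2$ for every $z>0$.
\end{fact}

\section{A Framework for Space-Optimal Rank Estimation}\label{sec:frame}
In this section we describe the data structure behind both algorithms. Let $K=\lceil200/\eps\rceil$, and let $L$ be the least positive even integer such that
\[Q:=2^{L/2}\ge20KLU^2.\]
Then $L\ge30$ and $L=\O{\log U}$. We set
\[M=KL,\qquad G=200L,\qquad \delta_t=2^{L+\lfloor Lt/(t+M)\rfloor}\quad(t\ge0).\]
The \emph{floor} $\delta_t$ is nondecreasing in $t$ and lies in $[2^L,2^{2L})$.

\paragraph{Components.}
The structure consists of the following.
\begin{itemize}
\item \emph{Zones.} The universe is partitioned, from left to right, into possibly empty intervals $Z_0,Z_1,\ldots$. Points of $Z_j$ have \emph{level} $j$. Between $Z_j$ and $Z_{j+1}$ lies the \emph{spacer} of level $j$, a location that is not a point of the universe.
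\item \emph{A trie}, such that each zone is a union of cells.
\item \emph{The archive.} A \emph{token} of level $j$ has mass $2^j$ and sits on the last point of a cell in $Z_j$. The spacer of level $j$ holds an integer mass $\lambda_j<2^{j+1}$. Tokens and spacer masses are called \emph{archived}.
\item \emph{Buckets.} Each zone is partitioned into intervals called buckets, each a union of cells. A bucket $J$ has an integer \emph{pending mass} $p(J)$. It is below $2^{\lev(J)}$, except just before the bucket is flushed, when it is below $2^{\lev(J)+1}$.
\item \emph{Charges.} Each point has an integer charge $c(x)\ge0$, which is constant on each cell.
\item \emph{Allowances.} Each bucket or spacer $J$ has an integer allowance $A(J)\ge0$.
\item The number $t$ of calls to \textsc{Flush} so far.
\end{itemize}
Initially $[U]$ is the zone $Z_0$, a single cell, and a single bucket with allowance $U$. Everything else is zero.

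\paragraph{Derived quantities.}
Let $a(x)$ be the archived mass strictly to the left of $x$. Let $m_j$ be the total mass, pending or archived, at levels at most $j$, with $m_{-1}=0$. The \emph{estimate} at $x$ is
\[r(x)=(\text{archived mass at or to the left of }x)+\sum_{J:\,\max J\le x}p(J).\]
For $x\in Z_j$, the \emph{weight} and the \emph{rounded weight} of $x$ are
\[w(x)=2^{\,c(x)-a(x)/(K2^j)},\qquad \hat w(x)=\max\left\{1,\,2^{\,c(x)-\lfloor a(x)/(K2^j)\rfloor}\right\}.\]
Both are constant on each cell, and $w\le\hat w\le1+2w$. We extend them additively to sets. Finally, for a bucket $J$ let
\[S(J)=\sum_{J'\text{ to the right of }J}2^{\lev(J)-\lev(J')}A(J'),\]
where $J'$ ranges over buckets and spacers.

\paragraph{Operations.}
The structure supports \textsc{Insert}$(x,g)$, which adds an integer mass $g$ with $1\le g\le2^{\lev(x)}$ at $x$. It is given in Algorithm~\ref{alg:insert}, and it calls Algorithms~\ref{alg:flush} and~\ref{alg:promote}. We write $\rho(x)$ for the total mass inserted at points at most $x$. Throughout this section, $n\le2^U$ is any number such that the total inserted mass is at most $2Gn$.

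\begin{algorithm}[!htb]
\caption{\textsc{Insert}$(x,g)$}\label{alg:insert}
\begin{algorithmic}[1]
\State Add $g$ to $p(J)$, where $J$ is the bucket containing $x$. If $p(J)\ge2^{\lev(J)}$, call \textsc{Flush}$(J)$
\For{$j=0,1,\ldots$}
\State If $m_j\ge4M2^j$, call \textsc{Promote}$(j)$
\EndFor
\While{adjacent buckets $J<J'$ of one zone satisfy $A(J)+A(J')\le\frac{S(J')+\delta_t}{32K}$}
\State Merge them, adding their pending masses and adding their allowances
\State If the merged bucket has pending mass at least $2^{\lev(J)}$, \textsc{Flush} it
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[!htb]
\caption{\textsc{Flush}$(I)$, for a bucket $I$ of level $j$}\label{alg:flush}
\begin{algorithmic}[1]
\State Put a new token on $\max I$ and subtract $2^j$ from $p(I)$
\If{$|I|\ge2$}
\State Add $1$ to $c(x)$ for all $x\in I$. Then set $B\gets\hat w(I)$ and $\beta\gets\left\lceil\frac{S(I)+\delta_t}{2K}\right\rceil$
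\For{each bucket or spacer $J$ to the right of $I$}
\State $A(J)\gets\lceil(1-\gamma(J))A(J)\rceil$, where $\gamma(J)=2^{j-\lev(J)}/(2K)$
\EndFor
\State While a cell in $I$ with at least two points has rounded weight above $B/32$, halve it
\State Group the cells of $I$ from left to right into \emph{pieces}, starting a new piece whenever the next cell would bring the rounded weight of the current piece above $B/32$
\State Add $A(I)+\beta-B$ to the allowance of the spacer of level $j$
\State Replace $I$ by the pieces. Piece $J$ gets allowance $\hat w(J)$, and the last piece inherits $p(I)$
\EndIf
\State $t\gets t+1$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[!htb]
\caption{\textsc{Promote}$(j)$}\label{alg:promote}
\begin{algorithmic}[1]
\State $P\gets\{x\in Z_j: r(x)\ge3M2^j\}$ and $y\gets\min P$ \Comment{$P$ is a suffix of $Z_j$}
\State If a bucket contains both $y-1$ and $y$, truncate it to end at $y-1$. It keeps its pending mass and its allowance
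\State Delete the buckets contained in $P$, adding their allowances to the spacer of level $j$
\State Collect, from left to right, the mass of the tokens in $P$, the pending mass of the deleted buckets (placed on their last points), and $\lambda_j$ (placed on $\max P$). Let $T$ be the total
\State Let the first $T\bmod2^{j+1}$ units be the new $\lambda_j$. Cut the rest into consecutive groups of $L2^{j+1}$ units, the last group possibly smaller
\State Turn each group into tokens of level $j+1$, placed at the position of its last unit. These positions, $\min P$ and $\max P$ are the \emph{reference points} of $P$
\State Delete the internal trie nodes contained in $P$. Refine the trie until every reference point of $P$ is a one-point cell
\State Move $P$ to $Z_{j+1}$ as a single bucket, with $p(P)=0$, $A(P)=|P|$ and $c=0$ on $P$
\end{algorithmic}
\end{algorithm}

We call a set $P$ moved by \textsc{Promote} a \emph{batch}. After the call, the spacer of level $j$ lies just before $\min P$. Let $h$ be the number of levels that have been used. We first record how the zones evolve. This part does not depend on the weights.

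\begin{lemma}\label{lem:zones}
The following hold at all times.
\begin{enumerate}
\item $m_j<(4M+1)2^j$ for all $j$.
\item \textsc{Promote}$(j)$ is called only with $P\neq\emptyset$, and afterwards $m_j<(3M+3)2^j$.
\item Every used level $j\ge1$ has $2^j\le\eps n$. In particular, $h=\O{\log(2+\eps n)}$ and $h\le2U$.
\item $t\le Q$ and $t\le2\eps nM$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove the first two claims together by induction on time. The quantity $m_j$ changes only through \textsc{Promote}$(j)$ and through insertions at levels at most $j$, each of which adds at most $2^j$. Before each insertion $m_j<4M2^j$, by the second claim. This gives the first claim.

If $Z_j$ is empty, then $m_j=m_{j-1}+\lambda_j<(4M+1)2^{j-1}+2^{j+1}<3M2^j$. So $Z_j$ is nonempty when \textsc{Promote}$(j)$ is called. At that time $r(\max Z_j)=m_j-\lambda_j\ge3M2^j$, so $P\ne\emptyset$. If $Z_j$ is empty after the call, the bound just given applies. Otherwise the new $m_j$ is at most the old $r(y-1)$, plus the pending mass of the truncated bucket, plus the new $\lambda_j$. This is less than $(3M+1+2)2^j$.

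Level $j\ge1$ is first used when $m_{j-1}\ge2M2^j$. Hence $2^j\le Gn/M\le\eps n$, which gives the third claim.

The zone $Z_j$ holds at most $5M$ tokens, and tokens leave it only through \textsc{Promote}$(j)$. Each such call removes a point from $Z_j$ permanently, so there are at most $U$ calls. Hence there are at most $5M(U+1)$ flushes of level $j$, and $t\le10MUh\le Q$. Also, each flush archives at least one unit of mass, and archived mass never becomes pending. So $t\le2Gn\le2\eps nM$.
\end{proof}

\subsection{Weights and Accuracy}
We now show that the allowances dominate the weights, and that a bucket that can cause an error has a small allowance.

\begin{lemma}\label{lem:inv}
After every flush, promotion and merge, all allowances are nonnegative and every bucket $J$ satisfies
\begin{align}
w(J)&\le A(J),\label{eq:I1}\\
A(J)&\le\frac{S(J)+\delta_t}{32K}+t\qquad\text{if }|J|\ge2.\label{eq:I2}
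\end{align}
Moreover, a flush halves fewer than $64$ cells and creates fewer than $64$ buckets.
\end{lemma}
\begin{proof}
Since $\delta_t\ge Q^2$ and $32K\le Q$, Lemma~\ref{lem:zones} gives
\begin{equation}\label{eq:small}
\max\{t,U\}\le Q\le\frac{\delta_t}{32K}.
\end{equation}
Thus both invariants hold initially. A merge preserves \eqref{eq:I1}, satisfies \eqref{eq:I2} by the merging condition, and leaves $S$ unchanged for the other buckets. Flushing a one-point bucket can only decrease weights and increase $t$ and $\delta_t$.

\emph{Promotion.} For points outside $P$, the charge is unchanged and $a(x)$ does not decrease, so their weights do not increase. The deleted allowances move to a spacer of the same level, which lies to the right of all remaining buckets of level at most $j$. So $S$ does not decrease for any remaining bucket, including the truncated one. The new bucket has $w(P)\le|P|=A(P)$, and it satisfies \eqref{eq:I2} by \eqref{eq:small}.

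\emph{Flushing a bucket $I$ of level $j$ with $|I|\ge2$.} Write $S$ and $\delta$ for the values of $S(I)$ and $\delta_t$ before the flush, and let $X=\frac{S+\delta}{32K}$. By \eqref{eq:I2} and \eqref{eq:small}, $A(I)\le2X$. The flush doubles the weights in $I$, so
\[B\le U+4A(I)\le9X\le\beta.\]
Hence the amount added to the spacer is nonnegative. We also note that, before the update,
\begin{equation}\label{eq:release}
\sum_{J\text{ to the right of }I}\gamma(J)A(J)=\frac{S}{2K}\le\beta.
\end{equation}
There are three kinds of buckets to check.
\begin{itemize}
\item A piece $J$ satisfies \eqref{eq:I1} because $w\le\hat w$. If $|J|\ge2$, then $A(J)\le B/32\le X/2$. Each allowance to the right of $I$ keeps at least half of its value, so $S(J)\ge S/2$. This gives \eqref{eq:I2}.
\item Let $J$ lie to the right of $I$, and let $\gamma=\gamma(J)\le\frac12$. The new token multiplies the weights in $J$ by $4^{-\gamma}\le1-\gamma$, so \eqref{eq:I1} is preserved. Everything to the right of $J$ has level at least $\lev(J)$, so $S(J)$ keeps at least a $1-\gamma$ fraction of its value. The new $A(J)$ is at most $1-\gamma$ times the old one, plus $1$. Since $t$ increases by $1$, \eqref{eq:I2} is preserved.
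\item Let $J$ lie to the left of $I$, at level $i\le j$. Its weight and allowance are unchanged. The pieces and the spacer together receive $A(I)+\beta$, so $S(J)$ gains $2^{i-j}\beta$. By \eqref{eq:release}, it loses at most $2^{i-j}\beta$.
\end{itemize}
Finally, every cell produced by halving has rounded weight above $B/64$, so there are fewer than $64$ halvings. Any two consecutive pieces have total rounded weight above $B/32$, so there are fewer than $64$ pieces.
\end{proof}

Let $\Phi$ be the sum of all allowances. The next lemma bounds it in two ways. The first bound controls the error, and the second controls the number of buckets.

\begin{lemma}\label{lem:phi}
We have $\Phi\le2^{3L}$ and $\Phi\le3\delta_t(1+t/M)^2$. Consequently, $c(x)\le8L$ for all $x$.
\end{lemma}
\begin{proof}
Merges do not change $\Phi$. Initialization and promotions add $1$ for each point and each level it enters, which is at most $Uh\le2U^2$ in total. There are at most $U+h$ allowances. So by \eqref{eq:release}, a flush performed when $t=s$ increases $\Phi$ by at most
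\[\beta-\frac{S(I)}{2K}+U+h\le\frac{\delta_s}{2K}+4U.\]
Since $2U^2+4UQ\le Q^2=\delta_0$, we obtain
\[\Phi\le\delta_0+\frac1{2K}\sum_{s<t}\delta_s.\]
The first bound follows from $t\le Q$ and $\delta_s<2^{2L}$.

For the second, the function $f(s)=Ls/(s+M)$ has derivative at least $\eta=LM/(t+M)^2$ on $[0,t]$. Therefore
\[\sum_{s<t}\delta_s\le2^{L+f(t)}\sum_{i\ge1}2^{-\eta i}\le\frac{2\delta_t}{\eta\ln2}\le3K\delta_t(1+t/M)^2.\]

Finally, let $x\in Z_j$. Then $w(x)\le\Phi$ by \eqref{eq:I1}, and $a(x)\le m_j\le5M2^j$. So $c(x)=\log w(x)+a(x)/(K2^j)\le3L+5L$.
\end{proof}

We can now bound the error of the estimate.

\begin{lemma}\label{lem:error}
If $x\in Z_j$, then $|r(x)-\rho(x)|\le40L2^j$. If also $j\ge1$, then $\rho(x)\ge M2^j$.
\end{lemma}
\begin{proof}
For the analysis, we give each unit of mass a position. It starts at the point where it was inserted. An archived unit is at its token or spacer, and a pending unit is somewhere in its bucket. Then $r(x)$ differs from the number of units at or to the left of $x$ by at most the pending mass of the bucket of $x$, which is less than $2^{j+1}$. That number differs from $\rho(x)$ by at most the number of moves that cross $x$, meaning that exactly one endpoint of the move is at or to the left of $x$. We count the crossings during the stay of $x$ at one level $i\le j$.

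Merges move nothing. A flush of $I$ moves all its pending units, fewer than $2^{i+1}$, to $\max I$. These cross $x$ only if $x\in I$ and $|I|\ge2$, and then $c(x)$ increases. By Lemma~\ref{lem:phi}, flushes cause at most $16L2^i$ crossings.

In \textsc{Promote}$(i)$, we move the pending units of the truncated bucket that lie in $P$ to $y-1$. All other moves are those in Algorithm~\ref{alg:promote}. A point $x\in P$ is crossed by fewer than $2^i$ pending units of its own bucket, fewer than $2^{i+1}$ units leaving the spacer, fewer than $2^{i+1}$ units entering it, and at most $L2^{i+1}$ units of a single group. The total is at most $(2L+5)2^i$, and $x$ then leaves level $i$.

The only point outside $P$ that can be crossed is $y-1$, by fewer than $2^i$ units of the truncated bucket. This happens to a point at most once per level, since it becomes $\max Z_i$ and so belongs to the next batch leaving $Z_i$.

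Summing over the levels,
\[|r(x)-\rho(x)|\le2^{j+1}+\sum_{i\le j}(18L+6)2^i\le(36L+14)2^j\le40L2^j.\]
If $j\ge1$, then just before $x$ entered $Z_j$ we had $r(x)\ge3M2^{j-1}$. At that time $\rho(x)\ge(3M-40L)2^{j-1}\ge M2^j$, and $\rho(x)$ never decreases.
\end{proof}

\subsection{Efficient Encoding of the Data Structure}
The buckets are stored explicitly, so we first bound their number.

\begin{lemma}\label{lem:buckets}
\textsc{Insert} terminates, and there are $\O{K\log(2+\eps n)}$ buckets at all times.
\end{lemma}
\begin{proof}
Consider a moment at which no merge is possible. For a bucket $J$, let
\[\sigma(J)=\frac{S(J)+\delta_t}{2^{\lev(J)}}=\frac{\delta_t}{2^{\lev(J)}}+\sum_{J'\text{ to the right of }J}\frac{A(J')}{2^{\lev(J')}}.\]
For adjacent buckets $J<J'$ in $Z_j$, the failure of the merging condition means that
\[\sigma(J')+\frac{A(J)+A(J')}{2^j}>\left(1+\frac1{32K}\right)\sigma(J').\]
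The left side is at most $\delta_t+\Phi$. It is also at most $\sigma(J'')$ for every bucket $J''$ to the left of $J$. Moreover, $\sigma\ge\delta_t2^{-h}$ everywhere. So if there are $q$ disjoint pairs of this kind, then
\[\left(1+\frac1{32K}\right)^q\le2^h\left(1+\frac{\Phi}{\delta_t}\right)\le2^{h+2}(1+2\eps n)^2,\]
by Lemmas~\ref{lem:zones} and~\ref{lem:phi}. Thus $q=\O{K\log(2+\eps n)}$. Pairing up the buckets within each zone shows that there are at most $2q+h$ of them.

During an insertion, the first flush and the promotions add at most $64+h$ buckets. A flush inside the merging loop follows the merge of two buckets with nonzero pending mass, and it leaves at most one piece with nonzero pending mass. No step of the loop increases the number of buckets with nonzero pending mass. So the number of flushes in the loop is at most the number of buckets at its start. Each adds fewer than $64$ buckets, which proves both claims.
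\end{proof}

The tokens and charges are $L$ times too numerous to be stored in words. We encode them along the trie.

\begin{lemma}\label{lem:encode}
The trie, the tokens and the charges can be encoded in $\O{hKL}$ bits.
\end{lemma}
\begin{proof}
Fix a nonempty zone $Z_j$. We first bound the number of past operations that still affect it.

\emph{At most $25$ of the batches that entered $Z_j$ intersect it now.} Let $j\ge1$, suppose there are $q$ such batches, and take $x\in Z_j$ from the earliest one. By Lemma~\ref{lem:zones}, between two calls to \textsc{Promote}$(j-1)$ a mass of at least $(M-3)2^{j-1}\ge M2^{j-2}$ is inserted at levels below $j$. All of it is to the left of $x$. By Lemma~\ref{lem:error},
\[(q-1)M2^{j-2}\le\rho(x)\le m_j+40L2^j\le6M2^j,\]
so $q\le25$. Each batch has at most $5M/(2L)+3\le3K$ reference points.

\emph{At most $5M+8L$ flushes of level $j$ were on buckets that intersect $Z_j$ now.} Let $I$ be such a bucket. If $\max I\in Z_j$, then the token created by the flush is still in $Z_j$, and there are at most $5M$ tokens there. Otherwise $I$ contains $\max Z_j$ and a point to its right. The flush then increased $c(\max Z_j)$, which is at most $8L$.

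We now count the internal nodes of the trie. A node that is not contained in one zone contains the last point of some zone, so there are at most $h\log U$ such nodes.

Let $v\subseteq Z_j$ be an internal node. If $j\ge1$ and $v$ meets two batches that entered $Z_j$, then it contains an endpoint of one of them, which is a reference point. Otherwise $j=0$, or $v$ lies inside one such batch $P$. In the latter case $v$ was created during or after the promotion of $P$, since that promotion deleted all internal nodes inside $P$. A node created by a promotion contains a reference point of the promoted batch. So in both cases $v$ was not created by a later promotion, as one of its points would have left $Z_j$.

Hence $v$ either contains a reference point of a batch counted above, or was created by a flush counted above. By Lemma~\ref{lem:inv}, the number of internal nodes contained in $Z_j$ is at most
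\[25\cdot3K\log U+64(5M+8L)=\O{KL}.\]

We write the trie in preorder. For each cell we write its number of tokens in unary, which takes $\O M$ bits per zone beyond one bit per cell. We also write, in signed unary, the difference between its charge and that of the previous cell of its zone, or its own charge if it is the first. On $Z_j$, the charge is a sum of at most $5M+8L$ indicator functions of intervals. So the absolute values of these numbers sum to $\O M$.
\end{proof}

We now collect the guarantees of the framework.

\begin{theorem}\label{thm:frame}
Suppose that the total inserted mass is at most $2Gn$, where $n\le2^U$, and that each pending mass and each spacer mass can be stored in $b$ bits. Then the structure uses
\[\O{\eps^{-1}\log(2+\eps n)\cdot(b+\log U)}\]
bits, and an insertion or a query takes $\poly(1/\eps,\log(nU))$ time. Moreover, $|r(x)-\rho(x)|\le G/5$ for $x\in Z_0$, and $|r(x)-\rho(x)|\le\frac\eps5\rho(x)$ for all other $x$.
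\end{theorem}
\begin{proof}
The error bounds follow from Lemma~\ref{lem:error}, since $40L=G/5$ and $40L/M\le\eps/5$.

A bucket or spacer needs $\O{\log U}$ bits for its position, $\O L$ bits for its allowance by Lemma~\ref{lem:phi}, and $b$ bits for its mass. The zone boundaries and the counter $t$ take $\O{hL}$ bits. With Lemmas~\ref{lem:buckets} and~\ref{lem:encode}, the state fits in the claimed space.

The derived quantities $a,r,\hat w,m_j$ and $S$ are not stored. Each has $\O{L+h}$ bits and can be computed exactly by scanning the encoding. The real weights $w$ appear only in the analysis. A flush, promotion or merge can therefore be carried out by polynomially many scans, writing the result to a second copy of the encoding. By the proof of Lemma~\ref{lem:buckets}, an insertion performs $\O{K\log(2+\eps n)}$ of these operations.
\end{proof}

\section{Relative-Error Quantiles in the Streaming Model}
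We now apply the framework. Each stream item is treated as $G$ \emph{grains} of the same value, which are processed one at a time. To answer a query $x$, we return $r(x)/G$, rounded to the nearest integer if $x\in Z_0$.

\subsection{The Deterministic Algorithm}
The deterministic algorithm calls \textsc{Insert}$(x,1)$ for every grain of value $x$.

\begin{theorem}\label{thm:det}
Let $U\ge1/\eps$. There is a deterministic one-pass algorithm that maintains an $\eps$-sketch of any stream over $[U]$ of length at most $2^U$. After $n$ items it has used
\[\O{\eps^{-1}\log(2+\eps n)\log(nU)}\]
bits of space. Updates and queries take $\poly(1/\eps,\log(nU))$ time.
\end{theorem}
\begin{proof}
We have $\rho(x)=G\cdot\rank(x)$, and the total mass is $Gn$. We apply Theorem~\ref{thm:frame}. If $x\in Z_0$, then $r(x)/G$ is within $1/5$ of the integer $\rank(x)$, so the answer is exact. Otherwise its relative error is at most $\eps/5$. A pending mass or spacer mass of level $j$ is less than $2^{j+1}$. So by Lemma~\ref{lem:zones} we may take $b=\O{\log(2+\eps n)}$.
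\end{proof}

Relative-error ranks are a standard tool for counting inversions~\cite{GZ03} and for sliding windows with out-of-order arrivals~\cite{CKT08}. These reductions give the following.

\begin{corollary}\label{cor:apps}
Under the assumptions of Theorem~\ref{thm:det}, $\O{\eps^{-1}\log(2+\eps n)}$ words suffice to approximate each of the following deterministically within a factor of $1\pm\eps$:
\begin{enumerate}
\item the number of pairs $i<i'$ with $x_i>x_{i'}$;
\item for items with timestamps in $[U]$ that arrive in any order, and for every $s$, the number of items with timestamp at least $s$.
\end{enumerate}
\end{corollary}
\begin{proof}
Run the sketch with the order of the universe reversed. The second quantity is then a rank. For the first, estimate the number of earlier and larger items just before each item is inserted, and sum these estimates.
\end{proof}

\subsection{The Randomized Algorithm}
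Only the pending masses and spacer masses need more than $\O{\log U}$ bits. We shorten them by sampling. Let $u_j=\max\{1,2^{j-L}\}$. For a grain of value $x$ whose current level is $j$, we call \textsc{Insert}$(x,u_j)$ with probability $1/u_j$, using fresh randomness. Otherwise we discard the grain.

\begin{theorem}\label{thm:rand}
Let $U\ge1/\eps$. There is a randomized one-pass algorithm that, for any fixed stream over $[U]$ of length at most $2^U$, maintains an $\eps$-sketch at all times with probability at least $1-1/U$. After $n$ items it has used $\O{\eps^{-1}\log(2+\eps n)\log U}$ bits of space.
\end{theorem}
\begin{proof}
Let $\rho^*(x)$ be the number of grains of value at most $x$ seen so far. Call a time \emph{bad} if $|\rho(x)-\rho^*(x)|>\frac\eps4\rho^*(x)$ for some $x$. Before the first bad time the total mass is at most $2Gn$, so the results of Section~\ref{sec:frame} apply.

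Fix $x$ and an integer $q\ge0$. Consider $D=\rho(x)-\rho^*(x)$ over the first $2^q$ grains of value at most $x$, stopped at the first bad time. This is a martingale, because the level of a grain is determined before its coin is tossed. A step has conditional variance $u_i-1$ for some $i\le\lev(x)$. This is zero if $\lev(x)=0$. Otherwise, by Lemma~\ref{lem:error},
\[u_i-1\le2^{\lev(x)-L}\le\frac{\rho(x)}{M2^L}\le\frac{2^{q+1}}{M2^L}.\]
By Fact~\ref{fact:kol} and $2^L\ge400K^2L^2U^4$,
\[\Pr\left[\max|D|>\frac{\eps2^q}{8}\right]\le\frac{128}{\eps^2M2^L}\le\frac1{LU^4}.\]
If the first bad time is witnessed by $x$ when $2^{q-1}<\rho^*(x)\le2^q$, then this event occurs for the pair $(x,q)$. There are at most $U+L\le UL$ relevant values of $q$. By a union bound, no time is bad with probability at least $1-1/U$.

Assume that no time is bad. If $x\in Z_0$, then every grain of value at most $x$ arrived at level $0$ and was inserted with mass $1$. So $\rho(x)=\rho^*(x)$, and the answer is exact as before. Otherwise,
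\[|r(x)-\rho^*(x)|\le\frac\eps5\rho(x)+\frac\eps4\rho^*(x)\le\eps\rho^*(x).\]

It remains to bound the space. Every pending mass and spacer mass of level $j$ is a multiple of $u_j$. Indeed, insertions add $u_j$, flushes subtract $2^j$, merges add such masses, and a promoted bucket starts with pending mass zero. The new $\lambda_j$ is a sum of multiples of $u_j$, reduced modulo $2^{j+1}$. As these masses are below $2^{j+1}$, Theorem~\ref{thm:frame} applies with $b=L+1$. The algorithm aborts if it would exceed the resulting space bound, which can happen only if some time is bad.
\end{proof}

\section{Lower Bounds}
We begin with a lower bound for maintaining many counters deterministically. The proof is a variant of the potential argument of Wang~\cite{Wang25}.

\begin{lemma}\label{lem:count}
Suppose that a deterministic algorithm with at most $2^S$ states processes unit increments to $D$ counters. Suppose also that it estimates every counter with error less than $B/8$ whenever all counters are at most $2B$, where $B$ is a positive integer. Then $S>\frac D2\log B-D-1$.
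\end{lemma}
\begin{proof}
Let $X=\{0,\ldots,B-1\}^D$. Consider inputs that load a vector of $X$ in round $0$ and then add a vector of $\{0,1\}^D$ in each of the rounds $1,\ldots,B$. Within a round the increments come in a fixed order. For each state reachable at the end of round $\tau$, take the smallest box $[\ell,u]\subset\mathbb{Z}^D$ containing all count vectors that lead to this state at the end of that round. For $x\in X$, let $\phi_\tau(x)$ be the maximum of $\sum_i(u_i-x_i)$ over those boxes that contain $x$. Every $x\in X$ lies in a box of round $0$, and $\phi_0(x)\ge0$.

Let $[\ell,u]$ attain $\phi_\tau(x)$, and let $e$ be the indicator vector of $\{i:x_i>\ell_i\}$. Adding $e$ in the next round leads to a state whose box contains $[\ell+e,u+e]$, and this box contains $x$. So $\phi_{\tau+1}(x)$ is defined and
\[\phi_{\tau+1}(x)\ge\phi_\tau(x)+\|e\|_1.\]
If $\|e\|_1<D/2$, then $x$ agrees with $\ell$ in more than half of the coordinates. For a fixed $\ell$, at most $2^DB^{D/2}$ vectors of $X$ do so.

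Suppose that $S\le\frac D2\log B-D-1$. Then in every round at least half of the vectors of $X$ gain at least $D/2$. Hence $\phi_B(x)\ge BD/4$ for some $x$, and some box has a side of length at least $B/4$. So two inputs lead to the same state although one counter differs by at least $B/4$ between them. All their counters are at most $2B$, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:lb}
Let $\eps\le\frac1{100}$, $\eps n\ge4$ and $U\ge(\eps^{-1}\log n)^2$, and consider streams of length at most $n$ over $[U]$. A one-pass algorithm that produces an $\eps$-sketch with probability at least $2/3$ needs $\Omega(\eps^{-1}\log(\eps n)\log U)$ bits. If it is deterministic, then it needs $\Omega(\eps^{-1}\log(\eps n)\log(nU))$ bits.
\end{theorem}
\begin{proof}
Let $k=\lfloor1/(100\eps)\rfloor$, $s=\lfloor\frac12\log(\eps n)\rfloor$ and $D=ks$. Then $D=\Theta(\eps^{-1}\log(\eps n))$ and $D\le\sqrt U$. For $1\le i\le D$, set $\mu_i=2^{\lfloor(i-1)/k\rfloor}$ and $R_i=\mu_1+\cdots+\mu_i$, with $R_0=0$. Note that $R_i<2k\mu_i$.

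\emph{Randomized algorithms.} Given a set of $D$ elements of $[U]$, insert its $i$-th smallest element $\mu_i$ times. The stream has length $R_D\le k2^s\le n$, and every rank is one of $R_0,\ldots,R_D$. Since $2\eps R_i<\mu_i=R_i-R_{i-1}$, the intervals $[(1-\eps)R_i,(1+\eps)R_i]$ are disjoint. An $\eps$-sketch therefore determines all ranks exactly, and so it determines the set. Fix the random bits so that the algorithm succeeds on at least $2/3$ of the sets. It must then use at least
\[\log\binom UD-1\ge\frac D2\log U-1\]
bits.

\emph{Deterministic algorithms.} Let $B=2^s$. We simulate an increment of counter $i$ by inserting $\mu_i$ copies of the element $i$. While all counters are at most $2B$, the stream has length at most $2Bk2^s\le n$, and $\rank(i)\le4Bk\mu_i$. Counter $i$ equals $(\rank(i)-\rank(i-1))/\mu_i$. So the sketch estimates it with error at most $8\eps kB<B/8$. By Lemma~\ref{lem:count}, the algorithm uses more than $D(s/2-1)-1$ bits.

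Together with the first bound, this gives $\Omega(D(s+\log U))$ bits. Finally, $\log n\le2s+2+\log\frac1\eps=\O{s+\log U}$, which proves the claim.
\end{proof}

\begin{thebibliography}{CKLTV21}

\bibitem[CKLTV21]{CKLTV21}
G.~Cormode, Z.~Karnin, E.~Liberty, J.~Thaler, and P.~Vesel\'y.
Relative error streaming quantiles. In \emph{PODS}, 2021.

\bibitem[CKMS06]{CKMS06}
G.~Cormode, F.~Korn, S.~Muthukrishnan, and D.~Srivastava.
Space- and time-efficient deterministic algorithms for biased quantiles over data streams. In \emph{PODS}, 2006.

\bibitem[CKT08]{CKT08}
G.~Cormode, F.~Korn, and S.~Tirthapura.
Time-decaying aggregates in out-of-order streams. In \emph{PODS}, 2008.

\bibitem[CV20]{CV20}
G.~Cormode and P.~Vesel\'y.
A tight lower bound for comparison-based quantile summaries. In \emph{PODS}, 2020.

\bibitem[CW89]{CW89}
B.~Chazelle and E.~Welzl.
Quasi-optimal range searching in spaces of finite VC-dimension. \emph{Discrete \& Computational Geometry}, 4, 1989.

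\bibitem[GK01]{GK01}
M.~Greenwald and S.~Khanna.
Space-efficient online computation of quantile summaries. In \emph{SIGMOD}, 2001.

\bibitem[GSW24]{GSW24}
M.~Gupta, M.~Singhal, and H.~Wu.
Optimal quantile estimation: beyond the comparison model. In \emph{FOCS}, 2024.

\bibitem[GSWY25]{GSWY25}
E.~Gribelyuk, P.~Sawettamalya, H.~Wu, and H.~Yu.
Near-optimal relative error streaming quantile estimation via elastic compactors. In \emph{SODA}, 2025.

\bibitem[GZ03]{GZ03}
A.~Gupta and F.~Zane.
Counting inversions in lists. In \emph{SODA}, 2003.

\bibitem[KLL16]{KLL16}
Z.~Karnin, K.~Lang, and E.~Liberty.
Optimal quantile approximation in streams. In \emph{FOCS}, 2016.

\bibitem[SBAS04]{SBAS04}
N.~Shrivastava, C.~Buragohain, D.~Agrawal, and S.~Suri.
Medians and beyond: new aggregation techniques for sensor networks. In \emph{SenSys}, 2004.

\bibitem[Wan25]{Wang25}
Y.~Wang.
Tight streaming lower bounds for deterministic approximate counting. In \emph{SODA}, 2025.

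\bibitem[WWXZ26]{WWXZ26}
L.~Wang, D.~P. Woodruff, S.~Xie, and S.~Zhou.
Space-optimal streaming algorithms via efficient encodings. arXiv:2611.40650, 2026.

\bibitem[ZW07]{ZW07}
Q.~Zhang and W.~Wang.
An efficient algorithm for approximate biased quantile computation in data streams. In \emph{CIKM}, 2007.

\end{thebibliography}
\end{document}
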